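# Periodic eigenvalues classify Anosov diffeomorphisms near irreducible toral automorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be an irreducible hyperbolic automorphism of $\mathbb T^d$. We prove that any two $C^\infty$ diffeomorphisms that are $C^2$-close to $A$ and have the same eigenvalues at corresponding periodic points are $C^\infty$ conjugate. Neither map is assumed to be linear, generic or volume preserving, and there is no further condition on $A$. If the eigenvalues of $A$ have distinct moduli, $C^1$-closeness suffices. This removes the transitivity hypothesis from Gogolev's 2008 theorem and proves the $C^\infty$ case of his regularity conjecture, which was open even on $\mathbb T^3$.

## 1. Introduction

Let $A\in GL(d,\mathbb Z)$ be hyperbolic. It is *irreducible* if its characteristic polynomial is irreducible over $\mathbb Q$. Any two diffeomorphisms $f,g$ that are $C^1$-close to $A$ satisfy $hf=gh$ for a unique homeomorphism $h$ close to the identity.

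We say that $f$ and $g$ have *the same periodic eigenvalues* if $Df^n(p)$ and $Dg^n(hp)$ have the same characteristic polynomial whenever $f^np=p$. This is necessary for $h$ to be a diffeomorphism. The local smooth classification problem asks whether it is sufficient.

**Theorem 1.** *Let $A$ be hyperbolic and irreducible, and let $K>0$. There is $\delta=\delta(A,K)>0$ with the following property. Let $f,g$ be $C^2$ diffeomorphisms within $C^1$-distance $\delta$ of $A$, with $\|D^2f\|,\|D^2g\|\le K$. Suppose they have the same periodic eigenvalues. Then:*

1. *$h$ is a $C^{1+\text{Hölder}}$ diffeomorphism;*
2. *if $f$ and $g$ are $C^\infty$, then $h$ is a $C^\infty$ diffeomorphism.*

*If the eigenvalues of $A$ have pairwise distinct moduli, then $\delta$ does not depend on $K$.*

Irreducibility cannot be dropped. De la Llave [L] gave the first counterexamples, and Gogolev [G, Theorem B] gave counterexamples near every reducible $A$.

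### Previous results

For $d=2$ the problem was solved by de la Llave, Marco and Moriyón [MM, L]. The higher-dimensional results below assume that the return maps are conjugate as linear maps.

* **One map linear.** After [G, GKS, DG, KS3], Wang [W] settled the case $g=A$ for every irreducible $A$, with no closeness assumption. The conjugacy is then $C^\infty$ for $C^\infty$ maps by Kalinin–Sadovskaya–Wang [KSW]. This describes one smooth conjugacy class in an infinite-dimensional family.
* **Arbitrary pairs on $\mathbb T^3$.** For real spectrum, Gogolev and Guysinsky [GG] proved that $h$ is $C^{1+\text{Hölder}}$. The non-real case was completed by Gogolev–Rodriguez Hertz [GRH] and Marshall Reber–Pavez-Molina [MP]. Higher regularity for real spectrum is recorded as open in [MP].
* **Arbitrary pairs on $\mathbb T^d$.** For real eigenvalues of distinct moduli, Gogolev [G, Theorem A] proved that $h$ is $C^{1+\text{Hölder}}$ if the intermediate foliations of $f$ are transitive ("Property $\mathcal A$"). He predicted that this hypothesis is unnecessary and conjectured higher regularity [G, Remark after Theorem A, and Conjecture 2]. The paper [GRH] treats codimension-one maps under additional hypotheses.

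Theorem 1 covers all pairs near every irreducible $A$ and gives $C^\infty$ regularity. It is local, so it does not contain the global theorem of [W]. We do not address the optimal regularity of $h$ for $C^r$ maps with $2<r<\infty$.

### Method

As in [GG, G, GKS], we climb the unstable flag. At each step we prove that $h$ is smooth along one block and preserves the next strong foliation. There are three new ingredients.

1. An accessibility lemma, proved by dimension theory, replaces the unknown density of intermediate leaves (§3).
2. A twisted transfer operator bounds the number of independent distributional derivatives of leafwise charts. This replaces conformality (§5).
3. Accessibility makes $h$ almost homogeneous in normal form coordinates, which forces it to be polynomial there (§7).

Several ideas are borrowed. Treating a small invariant subbundle first and then using irreducibility to reach the whole block comes from [W]. The use of dense translations to study accessibility classes goes back to [RH]. The representation in §4 is Parry's [P], used as in [CL, MP]. The principle that homogeneity implies smoothness appears in [Wi].

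## 2. Setting

### Conventions

Write $\mathbb R^d=E^s\oplus E^u$ and $E^u=E_1\oplus\dots\oplus E_\ell$. The eigenvalues of $A$ on $E_k$ have modulus $e^{\chi_k}$, with $0<\chi_1<\dots<\chi_\ell$. The eigenvalues of $A$ are simple, so we can choose an inner product making each $e^{-\chi_k}A|_{E_k}$ orthogonal. The symbols $E_{\le k}$, $E_{>k}$, and so on denote the corresponding sums.

The following constants may change from line to line.

* $c>0$ depends only on $A$.
* $\varepsilon>0$ can be made arbitrarily small by decreasing $\delta$, independently of $K$.
* $C$ may depend on $f$, $g$ and other fixed data.

"Hölder" always means *with exponent bounded below in terms of $A$ alone*, and on bounded sets if the domain is noncompact. The number of successive constructions below is bounded in terms of $A$, so we may always assume $\varepsilon\ll c$. We use the following elementary fact.

**(H)** If $\sup|F_n-F|\le Ce^{-cn}$, and the $F_n$ are Hölder with a common exponent and constants at most $Ce^{n/c}$, then $F$ is Hölder.

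To see this, compare points at distance $t$ using $n$ proportional to $|\log t|$.

### Foliations

Let $\eta=\eta_f$ be the bi-Hölder conjugacy near the identity with $f\eta=\eta A$. Thus $h=\eta_g\eta_f^{-1}$. We use these standard facts [HPS, G, GKS].

* There is a Hölder $Df$-invariant splitting, with unstable summands $E_k^f$, uniformly close to the linear one.
* The bundles $E^f_{\le k}$, $E^f_{\ge k}$ and $E_k^f$ are tangent to invariant foliations $W_{\le k}$, $W_{\ge k}$ and $W_k$. Their lifted leaves are graphs of small slope over the corresponding linear spaces, and they depend Hölder continuously on the point.
* The conjugacy preserves weak foliations: $\eta(x+E_{\le k})=W_{\le k}(\eta x)$.
* Inside unstable leaves, $W_{\ge k}$ is a uniformly $C^1$ foliation, by the $C^1$ section theorem.

For $v\in E_{\ge k}$, let $\sigma_vx=\sigma_v^kx$ be the unique point of $x+v+E_{<k}$ whose image under $\eta$ lies in $W_{\ge k}(\eta x)$. This defines a Hölder action of $E_{\ge k}$ on $\mathbb R^d$ and on $\mathbb T^d$, with
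$$A\sigma_v=\sigma_{Av}A.$$
Under $\eta$, the orbits of $E_{\ge k}$ and $E_k$ become the leaves of $W_{\ge k}$ and $W_k$. The action $\sigma^1$ is by translations.

### Narrow bundles

A *narrow bundle of weight $w$* is a Hölder vector bundle $\mathcal L$ over $\mathbb T^d$ with Hölder isomorphisms $B(x):\mathcal L_x\to\mathcal L_{Ax}$ whose iterates satisfy
$$\|B^n(x)\|\le Ce^{wn+\varepsilon|n|}\qquad(n\in\mathbb Z).$$
Subbundles are always Hölder and invariant. Morphisms are Hölder equivariant bundle maps between bundles of the same weight. A bundle is *flat* if it is isomorphic to a trivial bundle with constant $B$.

The main example is $\mathcal E_k(x)=E_k^f(\eta x)$, with $B_k=Df$ and weight $\chi_k$. We trivialize it by linear projection to $E_k$. Primes denote the corresponding objects for $g$.

Narrow bundles are fiber bunched, so they have holonomies $\mathcal L_x\to\mathcal L_y$ [KS1, Proposition 4.2]:
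$$H^s(y,x)=\lim_{n\to+\infty}B^n(y)^{-1}B^n(x)\qquad(y\in x+E^s),$$
$$H^u(y,x)=\lim_{n\to-\infty}B^n(y)^{-1}B^n(x)\qquad(y\in x+E^u).$$
Here nearby fibers are identified by local trivializations. These are the unique equivariant families equal to $I+O(\operatorname{dist}(x,y)^c)$ on local leaves. They compose along leaves, commute with morphisms, preserve subbundles, and are compatible with quotients and tensor operations. By (H) they are Hölder in $(x,y-x)$.

### Cocycles and affine charts

Let $V\subset E_{\ge k}$ be an $A$-invariant subspace, and let $\mathcal L$ have weight $\chi_k$. A *cocycle on $V$* is a Hölder map $\Theta(x,v)\in\mathcal L_x$, defined for $v\in V$, such that
$$\Theta(x,v+w)=\Theta(x,v)+H^u(x,\sigma_vx)\,\Theta(\sigma_vx,w).\tag{2.1}$$
It is *invariant* if $\Theta(Ax,Av)=B(x)\Theta(x,v)$. Invariance implies
$$|\Theta(x,v)|\le C(1+|v|)^{1+\varepsilon}.\tag{2.2}$$

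**Lemma 2.1.** *There are $C^1$ maps $\phi_p:W_{\ge k}(p)\to E_k^f(p)$ with the following properties.*

1. *$\phi_p^{-1}(0)=W_{>k}(p)$.*
2. *$\phi_p|_{W_k(p)}$ is a diffeomorphism onto $E_k^f(p)$, with derivative $I$ at $p$.*
3. *$\Phi_k(x,v)=\phi_{\eta x}(\eta\sigma_vx)$ is an invariant cocycle on $E_{\ge k}$ with values in $\mathcal E_k$.*

*In particular, $\Phi_k(x,\cdot):E_k\to\mathcal E_k(x)$ is a homeomorphism.*

*Proof.* Work in $\mathbb R^d$. Let $\Pi(p)$ be the projection to $E_k^f(p)$ along the other invariant bundles. Put $p_n=f^{-n}p$, $q_n=f^{-n}q$, and
$$\phi_p(q)=\lim_n Df^n(p_n)\,\Pi(p_n)(q_n-p_n).\tag{2.3}$$
On bounded sets, $|q_n-p_n|\le Ce^{-(\chi_k-\varepsilon)n}$. By Taylor's formula, consecutive terms of (2.3) differ by $O(e^{-(\chi_k-3\varepsilon)n})$. So the limit exists, is Hölder by (H), and satisfies $\phi_{fp}\circ f=Df(p)\phi_p$.

The derivatives in $q$ converge locally uniformly. The limit is zero on $E^f_{>k}(q)$ and is the unstable holonomy from $q$ to $p$ on $E_k^f(q)$. Comparing derivatives gives (2.1).

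The restriction to $W_k(p)$ is a diffeomorphism on a ball of uniform size, hence globally by equivariance. Finally, $\phi_p$ is constant on leaves of $W_{>k}$, and each such leaf in $W_{\ge k}(p)$ meets $W_k(p)$ exactly once. ∎

## 3. Accessibility and a linearity criterion

**Lemma 3.1.** *If $Y\ne0$ is an $A$-invariant subspace, every ball of radius $T$ in $Y$ is $CT^{-c}$-dense in $\mathbb T^d$.*

*Proof.* Choose an eigenvector $e\in Y\otimes\mathbb C$ with entries in $\mathbb Z[\lambda]$, where $\lambda$ is its eigenvalue. Its Galois conjugates span $\mathbb C^d$. So for $0\ne m\in\mathbb Z^d$, the number $m\cdot e$ is a nonzero algebraic integer with conjugates of size $O(|m|)$. Hence $|m\cdot e|\ge C^{-1}|m|^{1-d}$.

Take a standard bump function of integral one, supported in a ball of radius $r$. By its Fourier expansion, its average over a cube of side $T$ in $Y$ is $1+O(T^{-1}r^{-2d})$. This is positive when $r\ge CT^{-1/(2d)}$. ∎

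Fix $k$ and an invariant subspace $0\ne V\subset E_{\ge k}$. Write $\sigma_vx=x+b(x,v)$, and let $Y\subset E^u$ be the span of all $b(x,v)$ with $v\in V$. Since $b(Ax,Av)=Ab(x,v)$, the space $Y$ is invariant. It is also nonzero.

For $s\in E^s$ and $v\in V$, define a homeomorphism of $Y$ by
$$\sigma_{v,s}(y)=\sigma_v(y+s)-s=y+b(y+s,v).$$
It consists of a stable move, a move along $\sigma$, and another stable move. Let
$$\mathcal O_N=\{\sigma_{v_1,s_1}\cdots\sigma_{v_N,s_N}(0):\ |v_i|,|s_i|\le N\}.$$
These sets are compact and increase with $N$.

**Lemma 3.2 (accessibility).** *Some $\mathcal O_N$ contains a ball of $Y$. Consequently $A^n\mathcal O_N$ is $Ce^{-cn}$-dense in $\mathbb T^d$.*

*Proof.* The idea is that a cycle of top dimension in the accessible set cannot be moved off itself by small allowed isotopies.

We use Čech cohomology with compact supports and rational coefficients [Br]. Call $X\subset Y$ *admissible* if it is locally closed and lies in some $\mathcal O_N$. Let $j\le\dim Y$ be the largest integer with $H_c^j(X)\ne0$ for some admissible $X$.

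Let $\zeta$ be a linear functional on $H_c^j(X)$, with $X$ admissible. Its *support* is the set of $y\in X$ such that $\zeta$ is nonzero on the image of $H_c^j(U)$ for every neighborhood $U$ of $y$ open in $X$. The support is closed in $X$ and is compatible with restriction to open subsets. Maximality of $j$ gives two further facts.

(a) *A nonzero functional has nonempty support.* Indeed, $H_c^{j+1}(U\cap U')=0$ for open $U,U'\subset X$. So by Mayer–Vietoris, $H_c^j(U)\oplus H_c^j(U')\to H_c^j(U\cup U')$ is onto. Also, $H_c^j$ commutes with increasing unions of open sets. Hence a functional that vanishes locally is zero.

(b) *If $X$ is closed in an admissible $Z$, composing $\zeta$ with $H_c^j(Z)\to H_c^j(X)$ does not change the support.* Indeed, for $U$ open in $Z$, the map $H_c^j(U)\to H_c^j(U\cap X)$ is onto because $H_c^{j+1}(U\setminus X)=0$.

Fix an admissible $X$, a nonzero $\zeta$ with support $S$, and a point $p\in S$. Choose $r>0$ such that the ball $B(p,4r)$ misses the compact set $X_0=\overline X\setminus X$. Choose $t_0>0$ such that $|b(x,v)|<r$ for all $x$ and all $|v|\le t_0$.

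Fix such a $v$ and any $s\in E^s$. Put $F_t=\sigma_{tv,s}$ for $0\le t\le1$, and
$$Z=\bigcup_tF_t(\overline X),\qquad \Omega=B(p,2r).$$
The set $Z$ is compact and admissible. The maps $F_t:(\overline X,X_0)\to(Z,Z\setminus\Omega)$ form a homotopy of compact pairs. Therefore
$$F_t^*:H_c^j(Z\cap\Omega)\to H_c^j(X)$$
does not depend on $t$.

This map is restriction to the closed subset $F_t(X)\cap\Omega$, followed by the isomorphism induced by $F_t$, followed by extension from an open subset of $X$. By (b), the support of $\zeta\circ F_t^*$ is $F_t(S)\cap\Omega$. Thus $F_1(S)\cap\Omega=S\cap\Omega$.

It follows that $y+b(y+s,v)\in S$ for $y\in S\cap B(p,r)$. The numbers $r$ and $t_0$ do not depend on $s$. Since $E^s$ is dense in $\mathbb T^d$ and $S$ is closed within $B(p,4r)$, we get
$$y+b(x,v)\in S\qquad\text{for all }y\in S\cap B(p,r),\ x\in\mathbb T^d,\ |v|\le t_0.\tag{3.1}$$

Choose a basis $e_i=b(x_i,v_i)$ of $Y$. The continuous paths
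$$\gamma_i(t)=\lfloor t\rfloor e_i+b\bigl(x_i,(t-\lfloor t\rfloor)v_i\bigr)$$
stay within bounded distance of $te_i$. By Brouwer's theorem, for large $M$ the sums $\sum_i\gamma_i(t_i)$ with $0\le t_i\le M$ cover a ball $Q$ of $Y$.

Each point of $Q$ is thus a sum of boundedly many vectors $b(x,v)$ with $v$ bounded. Applying $A^{-n}$ makes all these summands, and their parameters $v$, arbitrarily small. By (3.1), $p+A^{-n}Q\subset S$ for large $n$. This proves the first claim, and the second follows from Lemma 3.1. ∎

A section $u$ is *parallel along $V$* if $u(\sigma_vx)=H^u(\sigma_vx,x)u(x)$ for all $x$ and all $v\in V$.

**Lemma 3.3.** *A Hölder section of a narrow bundle that is parallel along $V$ is invariant under all unstable holonomies.*

*Proof.* Rescale $B$ to have weight zero. Let $\mathcal S$ be the space of sections that are parallel along $V$ and Hölder with a fixed small exponent. The operator $(Tu)(x)=B(x)^{-1}u(Ax)$ preserves $\mathcal S$.

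For $x'=x+s$ with $s\in E^s$ bounded,
$$T^nu(x')-H^s(x',x)T^nu(x)=B^n(x')^{-1}\bigl[u(A^nx')-H^s(A^nx',A^nx)u(A^nx)\bigr]=O(e^{-cn}).$$
For a move along $V$, the corresponding difference is zero.

So if $u(0)=0$, then $T^nu=O(e^{-cn})$ on $\mathcal O_N$. Hence $u=O(e^{(\varepsilon-c)n})$ on $A^n\mathcal O_N$, and $u=0$ by Lemma 3.2.

Evaluation at $0$ is therefore injective on $\mathcal S$. It follows that $\mathcal S$ is finite-dimensional and that $T$ is conjugate to a restriction of $B(0)^{-1}$. In particular, the Hölder norm of $T^nu$ is $O(e^{\varepsilon n})$. For $x'\in x+E^u$, put $x_n=A^{-n}x$ and $x_n'=A^{-n}x'$. Then
$$u(x')-H^u(x',x)u(x)=B^n(x_n')\bigl[T^nu(x_n')-H^u(x_n',x_n)T^nu(x_n)\bigr].$$
The right side is $O(e^{(2\varepsilon-c)n})$, so the left side is zero. ∎

**Proposition 3.4 (linearity criterion).** *Let $0\ne V\subset\widetilde V\subset E_{\ge k}$ be invariant subspaces, and let $\Theta$ be an invariant cocycle on $\widetilde V$. Suppose $\Theta(x,\cdot)$ is linear on $V$ for every $x$. Then it is linear on $\widetilde V$ and vanishes on $\widetilde V\cap E_{>k}$.*

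*Proof.* Put $u_w(x)=\Theta(x,w)$. By (2.1), the identity
$$\Theta(x,v+w)=\Theta(x,v)+\Theta(x,w)\quad\text{for all }x\tag{3.2}$$
says exactly that $u_w$ is parallel under $\sigma_v$. It is symmetric in $v$ and $w$.

By hypothesis, (3.2) holds for $v,w\in V$. Lemma 3.3, applied to $u_w$, extends it to $v\in\widetilde V$ and $w\in V$. By symmetry, $u_v$ is then parallel along $V$ for every $v\in\widetilde V$. A second application of the lemma gives (3.2) for all $v,w\in\widetilde V$. By continuity, $\Theta(x,\cdot)$ is linear.

For $v\in\widetilde V\cap E_{>k}$, linearity and invariance give
$$\Theta(x,v)=B^n(A^{-n}x)\Theta(A^{-n}x,A^{-n}v)=O(e^{(\chi_k-\chi_{k+1}+\varepsilon)n}),$$
so $\Theta(x,v)=0$. ∎

## 4. What the periodic eigenvalues determine

Let $\Lambda\subset\mathbb T^d$ be the dense set of points homoclinic to $0$. For a narrow bundle $\mathcal L$, the operators
$$P=B(0),\qquad \varrho(z)=H^s(0,z)H^u(z,0)\quad(z\in\Lambda)$$
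define a representation of a free group on $\mathcal L_0$. Subbundles give subrepresentations, and morphisms give intertwiners.

Conversely, a subrepresentation or intertwiner can be transported to each $z\in\Lambda$ by either holonomy, with the same result. Nearby points of $\Lambda$ are joined by short stable and unstable segments that meet in $\Lambda$. The transported object is therefore Hölder on $\Lambda$, and it extends uniquely to a subbundle or morphism.

Thus narrow bundles have well-defined composition factors, and $\mathcal L$ is flat exactly when all $\varrho(z)=I$. In particular:
$$\text{every morphism from a flat bundle to an irreducible non-flat bundle is zero.}\tag{4.1}$$

**Lemma 4.1.** *If $f$ and $g$ have the same periodic eigenvalues, then $\mathcal E_k$ and $\mathcal E_k'$ have the same composition factors.*

*Proof.* At a periodic point, eigenvalues belonging to different blocks lie in disjoint ranges of moduli. So $B_k$ and $B_k'$ have equal traces over every periodic orbit. Rescale both to have weight zero.

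Fix $q\le2d^2$, points $z_1,\dots,z_q\in\Lambda$, and $n_i\in\{0,1\}$. The orbit segments from $A^{-N}z_i$ to $A^{N+n_i}z_i$ form a periodic pseudo-orbit with jumps $O(e^{-cN})$. A periodic orbit shadows it within $O(e^{-cN})$.

By equivariance of holonomies, the product of $B_k$ along the $i$-th segment is
$$(I+O(e^{-cN}))\,P^{N+n_i}\varrho(z_i)P^N\,(I+O(e^{-cN})).$$
All partial products are $O(e^{\varepsilon N})$. Comparing with the periodic orbit, we obtain
$$t(N):=\operatorname{tr}\prod_iP^{N+n_i}\varrho(z_i)P^N-\operatorname{tr}\prod_iP'^{\,N+n_i}\varrho'(z_i)P'^{\,N}=O(e^{-cN}).$$
On the other hand, $t(N)$ is a finite sum $\sum p_\lambda(N)\lambda^N$, with polynomials $p_\lambda$ and $|\lambda|\ge e^{-\varepsilon}$. Hence $t$ vanishes identically, and in particular $t(0)=0$.

So the two characters agree on all positive words of length at most $2d^2$. These words span the image of the group algebra in $\operatorname{End}\mathcal E_k(0)\oplus\operatorname{End}\mathcal E_k'(0)$. The characters are therefore equal, and the Brauer–Nesbitt theorem gives the claim. ∎

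## 5. A bound on derivatives of cocycles

For $1\le k\le\ell+1$, let $\nu=\nu_k$ be the equilibrium state of $A$ for the Hölder potential
$$\varphi=-\log\operatorname{Jac}(Df|E^f_{<k})\circ\eta.$$
It is unique, ergodic and fully supported, and it has the Gibbs property [B].

**Lemma 5.1.** *The measure $\nu_k$ is invariant under $\sigma^k$. Moreover, on some leaf of $W_{<k}$, almost every point with respect to leaf volume has a dense forward orbit.*

*Proof.* Pull back the Riemannian volumes of the leaves of $W_{<k}$ by $\eta$. Integrating them against Lebesgue measure on $E_{\ge k}$ gives measures $m^u$ on the leaves $x+E^u$. Integrating also over $E^s$ and normalizing gives a probability measure $m$ on $\mathbb T^d$.

The map $\sigma_v$ is a translation transversally to $E_{<k}$. Between leaves of $W_{<k}$ it is the $C^1$ holonomy of $W_{\ge k}$, whose Jacobian tends uniformly to $1$ as $v\to0$. Hence, in total variation,
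$$\|(\sigma_v)_*A^n_*m-A^n_*m\|=\|(\sigma_{A^{-n}v})_*m-m\|\to0.$$
So any limit $\mu$ of the averages $\frac1n\sum_{j<n}A_*^jm$ is invariant under both $A$ and $\sigma$.

We show that $\mu=\nu$. Put $p_0=\log|\det A|_{E_{\ge k}}|$, and let $\varphi^{(n)}$ denote Birkhoff sums. The Jacobian of $A$ for $m^u$ is $e^{p_0-\varphi}$. By bounded distortion, Bowen balls of a fixed small radius satisfy
$$m(B_n(x,r))\asymp e^{\varphi^{(n)}(x)-np_0}.\tag{5.1}$$
Thus $p_0$ is the pressure of $\varphi$.

The density of $A^j_*m$ with respect to $m$ has bounded ratios on local unstable leaves, uniformly in $j$. So the upper bound in (5.1) holds uniformly for the measures $A^j_*m$, and hence for $\mu$. The Brin–Katok formula gives $h_\mu\ge p_0-\int\varphi\,d\mu$. Therefore $\mu=\nu$.

For the second claim, let $X$ be the set of points whose forward orbit avoids a ball $B(z,2r)$. Let $X_n$ be the set of points whose first $n$ iterates avoid $B(z,r)$. Take a maximal $(n,r)$-separated subset of $X$. Its Bowen balls of radius $r$ cover $X$, and those of radius $r/2$ are disjoint subsets of $X_n$. By (5.1) and the Gibbs property, $m(X)\le C\nu(X_n)\to0$. So $m$-almost every forward orbit is dense, and Fubini's theorem finishes the proof. ∎

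Let $V\subset E_k$ be invariant. A cocycle $\Theta$ on $V$ is *tempered* if, for $n\ge0$, the cocycles
$$\Theta_n(x,v)=B^n(A^{-n}x)\Theta(A^{-n}x,A^{-n}v)$$
have Hölder norm $O(e^{\varepsilon n})$ on $\{|v|\le1\}$. Invariant cocycles are tempered. For $v\in V$, let $\partial_v\Theta$ denote the family, indexed by $x$, of distributional derivatives of $\Theta(x,\cdot)$ on $V$.

The next proposition is the only place where $\delta$ depends on $K$.

**Proposition 5.2.** *Let $\mathcal L$ be a subbundle or quotient of $\mathcal E_k$, of rank $r$. Then the derivatives $\partial_v\Theta$, for all $v\in V$ and all tempered $\mathcal L$-valued cocycles $\Theta$ on $V$, together span a space of dimension at most $r$.*

*Proof.* **Step 1: the bundle is almost constant.** With $K$ fixed, $\varphi$ and $B_k$ have uniformly bounded Hölder norms. They converge uniformly to constants as $\delta\to0$. By interpolation they converge in a Hölder norm, and the holonomies converge to $I$ in a Hölder norm.

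A subbundle of $\mathcal E_k$ is invariant under both holonomies. By local product structure it is therefore the graph, over its fiber at $0$, of a family of linear maps with Hölder norm $o(1)$. This bound is uniform over subbundles. So we can trivialize $\mathcal L$ in such a way that $\widehat B=e^{-\chi_k}B$ is Hölder-close to a constant orthogonal matrix $O$.

**Step 2: correlations have asymptotic rank at most $r$.** For Hölder maps $u,a:\mathbb T^d\to\mathbb R^r$, set
$$I_n(u,a)=\int\bigl\langle u(x),\widehat B^n(x)^{-1}a(A^nx)\bigr\rangle\,d\nu(x).$$
We claim that $I_n$ is within $Ce^{-cn}\|u\|\|a\|$, in Hölder norms, of a bilinear form of rank at most $r$.

Code $A$ by a fixed mixing subshift of finite type, with shift $\tau$. Fix an admissible past for each symbol. Use stable holonomy to identify each fiber with the fiber over the sequence having the same future and this fixed past. Then $\widehat B$ depends only on the future, and it remains Hölder-close to $O$.

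Let $p$ be the normalized one-sided weight of the Gibbs measure $\nu$. By continuity of the Ruelle–Perron–Frobenius data [PP], it is Hölder-close to the weight of the measure of maximal entropy. So the operator
$$\mathcal Tu(\omega)=\sum_{\tau\omega'=\omega}p(\omega')\,\widehat B(\omega')^{-\mathsf T}u(\omega')$$
on one-sided Hölder functions is close in norm to $\mathcal T_0\otimes O$. Here $\mathcal T_0$ is the normalized transfer operator of the measure of maximal entropy.

The operator $\mathcal T_0\otimes O$ has $r$ eigenvalues on the unit circle, counted with multiplicity. The rest of its spectrum lies in a disc of radius $e^{-c}$. Perturbation theory, uniformly over the compact set of matrices $O$, shows that $\mathcal T^n$ is an operator of rank $r$ plus $O(e^{-cn})$.

Now replace $u,a$ by their conditional expectations $u_l,a_l$ on the coordinates $-l,\dots,l$. This changes $I_n$ by at most $Ce^{\varepsilon n-cl}\|u\|\|a\|$. Shifting by $l$ gives
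$$I_n(u_l,a_l)=\int\langle\mathcal T^n\tilde u,\tilde a\rangle\,d\nu,\qquad \tilde u=(\widehat B^l)^{\mathsf T}(u_l\circ\tau^l),\quad \tilde a=(\widehat B^l)^{-1}(a_l\circ\tau^l).$$
The functions $\tilde u,\tilde a$ are one-sided and depend linearly on $u,a$. Their norms are at most $Ce^{l/c}\|u\|$ and $Ce^{l/c}\|a\|$. Taking $l$ to be a small multiple of $n$, depending only on $A$, proves the claim.

**Step 3: derivatives are limits of correlations.** For $\theta=\partial_v\Theta$ and $\kappa\in C_c^\infty(V)$, put
$$\theta[\kappa](x)=-\int\Theta(x,w)\,\partial_v\kappa(w)\,dw.$$
Since $\nu$ has full support, the functionals $\lambda_{u,\kappa}(\theta)=\int\langle u,\theta[\kappa]\rangle\,d\nu$, with $u$ smooth, separate points in the span of the derivatives.

Let $\kappa_0$ be a bump function of integral one in the unit ball, and let $\kappa_n=|\det A^n|_V|\,\kappa_0\circ A^n$. A change of variables gives
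$$\theta[\kappa_n](x)=\widehat B^n(x)^{-1}a_n(A^nx),\qquad a_n(y)=-e^{-n\chi_k}\int\Theta_n(y,w)\,\partial_{A^nv}\kappa_0(w)\,dw.$$
The Hölder norm of $a_n$ is $O(e^{\varepsilon n})$. By (2.1),
$$\theta[\kappa*\kappa_n](x)=\int\kappa(w)\,H^u(x,\sigma_wx)\,\theta[\kappa_n](\sigma_wx)\,dw.$$
The left side converges uniformly to $\theta[\kappa]$. Since $\nu$ is $\sigma$-invariant, we obtain
$$\lambda_{u,\kappa}(\theta)=\lim_nI_n(u_\kappa,a_n),\qquad u_\kappa(y)=\int\kappa(w)\,H^u(\sigma_{-w}y,y)^{\mathsf T}u(\sigma_{-w}y)\,dw.$$
The Hölder function $u_\kappa$ depends only on the functional, and $a_n$ depends only on $(\Theta,v)$. By Step 2, every finite matrix $(\lambda_i(\theta_j))$ is a limit of matrices of rank at most $r$. So it has rank at most $r$. ∎

## 6. The conjugacy is $C^{1+\text{Hölder}}$

From now on, $f$ and $g$ have the same periodic eigenvalues.

**Proposition 6.1.** *For each $k$, the actions $\sigma^k$ of $f$ and $g$ coincide. Moreover, there is an isomorphism $J_k:\mathcal E_k\to\mathcal E_k'$ with $\Phi_k'=J_k\Phi_k$ on $E_{\ge k}$.*

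*Proof.* The actions coincide for $k=1$. Assume they coincide for $k$, and drop the index $k$ from bundles and cocycles.

It suffices to find an isomorphism $J$ with $\Phi'=J\Phi$ on $E_k$. Indeed, Proposition 3.4, applied to $\Phi'-J\Phi$, then gives equality on $E_{\ge k}$. So $\Phi$ and $\Phi'$ have the same zeros. By Lemma 2.1, $h$ preserves $W_{>k}$, and hence the actions $\sigma^{k+1}$ coincide.

**One-dimensional blocks.** Here we do not use Proposition 5.2. Lemma 4.1 gives an isomorphism $J_0:\mathcal E\to\mathcal E'$. For $0\ne v\in E_k$, write
$$\Phi'(x,v)=R(x,v)\,J_0(x)\Phi(x,v).$$
The function $R$ is continuous and nonzero, and $R(Ax,Av)=R(x,v)$. Hence it is bounded.

By (2.1), the values of $R$ are the difference quotients of $h$ in the charts of Lemma 2.1. So $h$ is Lipschitz in these charts, and $\lim_{v\to0}R(x,v)$ exists at almost every point $\eta x$ of every leaf of $W_k$.

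The foliation $W_k$ is $C^1$ inside $W_{\le k}$. By Fubini's theorem and Lemma 5.1 for $k+1$, the limit exists at some $x$ with dense forward orbit. Call it $\lambda$. Then $R(A^nx,v)=R(x,A^{-n}v)\to\lambda$ for every $v\ne0$. So $R\equiv\lambda$, and we take $J=\lambda J_0$.

**General blocks.** Let $m=\dim E_k$. Let $F\subset\mathcal E$ be a minimal nonzero subbundle, of rank $r$. Define the invariant subspace
$$V=\{v\in E_k:\ \partial_v(\Phi\bmod F)=0\},$$
where the cocycle is restricted to $E_k$.

Proposition 5.2, applied to $\mathcal E/F$, gives $\dim V\ge r$. The map $\Phi(x,\cdot)$ injects $V$ continuously into $F_x$, so $\dim V=r$ by invariance of domain. By Proposition 3.4, $\Phi\bmod F$ is linear on $E_k$. It is onto and vanishes on $V$. Therefore
$$\mathcal E/F\ \text{ is isomorphic to the constant bundle }(E_k/V,\,A).\tag{6.1}$$
Define $F'$ and $V'$ in the same way for $g$.

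*Case 1: $F$ is flat.* Let $u_1,\dots,u_r$ be a frame of $F$ in which $B$ is constant. For a linear functional $\xi$ on $V$, the maps $(x,v)\mapsto\xi(v)u_i(x)$ are tempered cocycles. Their derivatives already span an $r$-dimensional space.

By Proposition 5.2, each derivative of $\Phi|_V$ belongs to this space. So $\Phi(x,\cdot)$ is linear on $V$, and by Proposition 3.4 it is linear on $E_k$.

Thus $\Phi$ is an isomorphism from the constant bundle $E_k$ to $\mathcal E$. By Lemma 4.1, $F'$ is flat as well, so the same holds for $\Phi'$. Take $J=\Phi'\Phi^{-1}$.

*Case 2: $F$ is not flat.* By (6.1), $F$ is the only non-flat composition factor of $\mathcal E$. Lemma 4.1 then gives an isomorphism $J_0:F\to F'$. It also shows that $A$ has the same eigenvalues on $E_k/V$ and on $E_k/V'$. Since these eigenvalues are simple, $V=V'$.

Consider the two $F$-valued invariant cocycles $\Phi$ and $\Psi=J_0^{-1}\Phi'$ on $V$. Since $\Phi(x,\cdot)$ is injective, so is $v\mapsto\partial_v\Phi$. By Proposition 5.2 there is a unique $R\in\operatorname{End}(V)$ with
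$$\partial_v\Psi=\partial_{Rv}\Phi\qquad(v\in V).$$
Invariance and uniqueness give $RA=AR$. Let $V_0\subset V$ be a minimal nonzero $A$-invariant subspace. Then $R$ preserves $V_0$. Either it acts there as a real scalar $\lambda$, or $V_0\cong\mathbb C$ and it acts as $\lambda+i\mu$ with $\mu\ne0$.

Suppose the latter. In real coordinates on $V_0$,
$$\partial_1\Psi=\lambda\partial_1\Phi+\mu\partial_2\Phi,\qquad \partial_2\Psi=-\mu\partial_1\Phi+\lambda\partial_2\Phi.$$
Hence $(\partial_1^2+\partial_2^2)\Phi=0$. Mollifying on $V$ and passing to the limit shows that $\Phi(x,\cdot)|_{V_0}$ is harmonic. By (2.2) and Liouville's theorem, it is linear. It is therefore a nonzero morphism from the constant bundle $V_0$ to $F$, contradicting (4.1).

So $\Psi-\lambda\Phi$ vanishes on $V_0$. By Proposition 3.4 it is linear on $V$, and by (4.1) it is zero. Thus $\Phi'=\lambda J_0\Phi$ on $V$.

Let $G\subset\mathcal E\oplus\mathcal E'$ be the graph of $\lambda J_0$, a subbundle of rank $r$. The cocycle $(\Phi,\Phi')\bmod G$ vanishes on $V$. By Proposition 3.4 it is linear on $E_k$, of rank at most $m-r$. So $(\Phi,\Phi')(x,E_k)$ lies in a subspace of dimension at most $m$.

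This subspace projects onto both $\mathcal E(x)$ and $\mathcal E'(x)$. It is therefore the graph of a linear isomorphism $J(x)$, and $\Phi'=J\Phi$ on $E_k$. This identity makes $J$ equivariant. Evaluating it on a local frame $\Phi(x,v_1),\dots,\Phi(x,v_m)$ shows that $J$ is Hölder. ∎

**Proof of Theorem 1(1).** On $W_k(p)$ we have
$$h=(\phi'_{hp})^{-1}\circ J_k(\eta^{-1}p)\circ\phi_p.$$
So $h$ is $C^1$ along $W_k$. Its derivative there is $J_k\circ\eta^{-1}$, which is invertible and Hölder on $\mathbb T^d$. The same argument for $f^{-1},g^{-1}$ treats the stable blocks.

Two points at small distance $t$ are joined by at most $d$ arcs in the leaves of these foliations, of total length $O(t)$. Integrating along the arcs shows that $h$ is differentiable and that $Dh$ is the direct sum of the leafwise derivatives. So $Dh$ is Hölder and invertible.

If all blocks are one-dimensional, Proposition 5.2 was not used, so $\delta$ is independent of $K$. ∎

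## 7. The conjugacy is $C^\infty$

Assume now that $f$ and $g$ are $C^\infty$. This section uses Proposition 6.1 but makes no further use of $K$.

### Normal forms

We use the normal form theorem for foliations with narrow band spectrum [GK, KS2, K]. It gives $C^\infty$ diffeomorphisms $N_p:W^u(p)\to E^{u,f}(p)$ with $N_p(p)=0$ and $D_pN_p=I$. They depend continuously on $p$ in the $C^\infty$ topology on bounded sets. The maps $N_{fp}fN_p^{-1}$, and the maps $N_qN_p^{-1}$ for $q\in W^u(p)$, are sub-resonance polynomials up to translation. In particular they have the form
$$y_i\longmapsto M_iy_i+P_i(y_1,\dots,y_{i-1}),\qquad 1\le i\le\ell,\tag{7.1}$$
with $M_i$ linear and $P_i$ polynomial of degree at most $\chi_\ell/\chi_1$.

We also need $N_p$ to be Hölder in $p$. This follows from the standard construction, as we now recall. Represent $f^{-1}$ by maps $F_p$, in charts obtained by projecting $W^u(p)$ to its tangent space at $p$. These maps are uniformly $C^\infty$ and are Hölder in $p$. By interpolation, their derivatives are also Hölder in $p$. Rescale the charts to make the nonlinear terms small, so that the exponential rates below depend only on $A$.

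One first finds, degree by degree, the Taylor polynomial $\overline N_p$ of degree $\lfloor\chi_\ell/\chi_1\rfloor$ and the normal form $\overline F_p$. The nonlinear sub-resonance terms of $\overline N_p$ are set to zero. Its other nonlinear terms are sums of geometrically convergent series along the orbit. Then
$$N_p=\lim_n(\overline F_p^{\,n})^{-1}\circ\overline N_{f^{-n}p}\circ F_p^n,$$
with exponential convergence. Fact (H) applies at each of these finitely many steps.

We regard $y=N_{\eta x}\circ\eta$ as coordinates on $x+E^u$, with $y_i\in\mathcal E_i(x)$. We call (7.1) the *transition from $x$ to $x'$*, where $x'=Ax$ or $x'\in x+E^u$. In the first case $M_i=B_i(x)$. In the second case $M_i$ is equivariant and equals $I+O(\operatorname{dist}(x,x')^c)$, so it is the holonomy $H^u_i(x',x)$ of $\mathcal E_i$.

By (7.1), the first nonzero coordinate of a point transforms linearly under the dynamics. Comparing backward contraction rates and dimensions gives $W_{\ge k}(p)=\{y_{<k}=0\}$. On this leaf $y_k=\phi_p$, by (2.3). Changing the base point shows that the leaves of $W_{\ge k}$ in $W^u(p)$ are exactly the level sets of $y_{<k}$.

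### Equivariant functions are polynomial

Below, all ranks, weights and degrees of polynomials are bounded in terms of $A$.

Let $0\le j<\ell$, and let $\mathcal L$ be a narrow bundle. A *field of level $j$* is a jointly Hölder family of maps $\psi_x:\mathcal E_{\le j}(x)\to\mathcal L_x$ such that
$$\psi_{x'}\circ T-M\psi_x\quad\text{is a polynomial}\tag{7.2}$$
for every transition $T$ from $x$ to $x'$. Here $M$ is $B(x)$ or $H^u(x',x)$, according to the type of transition.

**Lemma 7.1.** *For a field of level $j\ge1$, the restrictions $u_x=\psi_x|_{\mathcal E_j(x)}$ are polynomials.*

*Proof.* Let $w$ be the weight of $\mathcal L$, and put $\vartheta=w/\chi_j$. Fix an integer $n_0\ge\vartheta$ bounding the degrees in (7.2). Write $\equiv$ for equality modulo polynomials of degree at most $n_0$, and set
$$\|u\|_R=\inf_{\deg P\le n_0}\ \sup_{|y|\le R}|u(y)-P(y)|.$$
From (7.2) we have
$$u_{A^nx}\equiv B^n(x)\,u_x\circ B_j^n(x)^{-1},\tag{7.3}$$
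and, for $x'=\sigma_v^jx$,
$$u_{x'}\bigl(H_j^u(x',x)y\bigr)\equiv H^u(x',x)\,u_x\bigl(y+\Phi_j(x,v)\bigr).\tag{7.4}$$

**Step 1: every $u_x$ is almost a linear image of $u_0$.** We claim that for each $x$ and $n$ there are linear isomorphisms $L,Q$ with
$$\|L^{\pm1}\|,\|Q^{\pm1}\|\le Ce^{\varepsilon n},\qquad \|u_x-Lu_0\circ Q\|_R\le C_Re^{-cn}\quad\text{for all }R.\tag{7.5}$$

Let $x'=x+s$ with $s\in E^s$ bounded. After identification by stable holonomies, $u_{A^nx}$ and $u_{A^nx'}$ differ by $O(e^{-cn})$ on the unit ball. Pulling back by (7.3) gives
$$\|u_{x'}-H^su_x\circ(H_j^s)^{-1}\|_r\le Cr^{\vartheta+c}\qquad(0<r\le1).$$
For a move along $\sigma^{j+1}$, the analogous difference with unstable holonomies is zero. This follows from (7.4), because $\Phi_j$ vanishes along $W_{>j}$.

Apply Lemma 3.2 to the action $\sigma^{j+1}$ of $E_{>j}$, which is nonzero because $j<\ell$. For $x\in\mathcal O_N$, composing boundedly many moves gives
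$$\|u_x-Lu_0\circ Q\|_r\le Cr^{\vartheta+c},$$
with $L^{\pm1}$ and $Q^{\pm1}$ uniformly bounded.

Now apply (7.3) at $x$ and at the fixed point $0$. This gives (7.5) at $A^nx$, with the maps $B^n(x)LB(0)^{-n}$ and $B_j(0)^nQB_j^n(x)^{-1}$. The set $A^n\mathcal O_N$ is $Ce^{-cn}$-dense and the field is Hölder. So (7.5) holds at every point.

**Step 2: $u_0$ is smooth on an open set.** The Lie group $\Gamma=GL(\mathcal L_0)\times\operatorname{Aff}(\mathcal E_j(0))$ acts on functions by $(L,\alpha)u=Lu\circ\alpha^{-1}$. It acts on $\mathcal E_j(0)$ through $\alpha$. Let $G=\{\gamma:\gamma u_0\equiv u_0\}$. This is a closed subgroup. Let $\mathfrak g$ be its Lie algebra, and fix a complement $\mathfrak m$ of $\mathfrak g$.

Write $\gamma$ near the identity as $e^Ye^X$, with $X\in\mathfrak g$ and $Y\in\mathfrak m$ small. We first show that for some fixed $R$,
$$|Y|\le C\|\gamma u_0-u_0\|_R.\tag{7.6}$$
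For each test function $\kappa$ annihilating the polynomials of degree at most $n_0$, the function $\gamma\mapsto\int\langle\gamma u_0,\kappa\rangle$ is smooth and right $G$-invariant. This class of test functions is $\Gamma$-invariant and detects the relation $\equiv$. So the differentials of these functions at the identity have common kernel exactly $\mathfrak g$. Finitely many of them therefore define an immersion of $\Gamma/G$ near the base point. This gives (7.6).

Next, let $a$ range over a bounded subset of $\mathcal E_j(0)$. Write $a=\Phi_j(0,v)$ with $v\in E_j$, and combine (7.4) with (7.5) at $\sigma^j_v0$. For each $n$ we get $\gamma_a\in\Gamma$ with
$$\gamma_a\cdot0=a,\qquad\|\gamma_a^{\pm1}\|\le Ce^{\varepsilon n},\qquad\|\gamma_au_0-u_0\|_{2R+1}\le Ce^{-cn}.$$
Here $\Gamma$ is viewed as a matrix group.

Suppose that $G$ has no open orbit in $\mathcal E_j(0)$. Near a point where the orbit dimension is maximal, the local orbits form a smooth foliation of positive codimension. So on a small ball there is a smooth function $\xi$, with $d\xi\ne0$, that is constant along local orbits.

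Choose $M$ points in a smaller ball whose $\xi$-values differ pairwise by at least $1/(CM)$. The bounds on $\gamma_a^{\pm1}$ and the pigeonhole principle show that, for a suitable $M\le Ce^{\varepsilon n}$, two of these points $a\ne a'$ have $\gamma=\gamma_a\gamma_{a'}^{-1}$ in a prescribed small neighborhood of the identity. Then $\gamma\cdot a'=a$, and
$$\|\gamma u_0-u_0\|_R\le\|\gamma(u_0-\gamma_{a'}u_0)\|_R+\|\gamma_au_0-u_0\|_R\le Ce^{-cn}.$$
By (7.6), $|\xi(a)-\xi(a')|\le Ce^{-cn}$. For large $n$ this contradicts the separation $C^{-1}e^{-\varepsilon n}$.

So $G$ has an open orbit. For $\gamma=(L,\alpha)\in G$, write $\gamma u_0=u_0+P_\gamma$. Pairing with test functions shows that the polynomial $P_\gamma$ depends smoothly on $\gamma$. The identity $u_0(\alpha^{-1}a)=L^{-1}(u_0(a)+P_\gamma(a))$ then shows that $u_0$ is smooth on the open orbit.

**Step 3: conclusion.** By (7.4), some $u_x$ is smooth near the origin. Taylor's formula and (7.3) give
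$$\|u_{A^nx}\|_1\le Ce^{(w+\varepsilon)n}e^{-(n_0+1)(\chi_j-\varepsilon)n}\to0.$$
So $\|u_z\|_1=0$ at a limit point $z$ of this orbit.

Applying (7.5) at $z$ gives $\|u_0\|_{r_n}\le Ce^{-cn}$, with $r_n=C^{-1}e^{-\varepsilon n}$. Given $R$, apply (7.3) at $0$ with $O(\varepsilon n)+O_R(1)$ iterates. This yields $\|u_0\|_R\le C_Re^{(\varepsilon-c)n}$ for all $n$. Hence $u_0\equiv0$, and (7.5) gives $u_x\equiv0$ for every $x$. ∎

**Proposition 7.2.** *Every field consists of polynomials.*

*Proof.* We induct on the level $j$. The case $j=0$ is trivial.

Apply Lemma 7.1 at all base points of an unstable leaf and use (7.2). This shows that $\psi_x$ is polynomial in $y_j$ for each fixed $y_{<j}$:
$$\psi_x(y)=\sum_{q=0}^{n_0}a_{q,x}(y_{<j})\,[y_j^{\otimes q}].$$
The coefficients $a_q$ take values in the narrow bundles $\operatorname{Hom}(\operatorname{Sym}^q\mathcal E_j,\mathcal L)$. They are jointly Hölder, by polynomial interpolation.

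Suppose $a_{q'}$ is polynomial for all $q'>q$. Compare the terms of degree $q$ in $y_j$ in (7.2), using the triangular form (7.1). The higher coefficients contribute only polynomials, so $a_q$ is a field of level $j-1$. It is polynomial by the induction hypothesis. Descending induction on $q$ finishes the proof. ∎

**Proof of Theorem 1(2).** Let $y$ and $z$ be the normal form coordinates of $f$ and $g$ on $x+E^u$. The map $y\mapsto z$ represents $h$ on the unstable leaf.

By Proposition 6.1 the two strong foliations $W_{\ge k}$ correspond, and $z_k=J_k(x)y_k$ on the leaf through the base point. Change the base point using (7.1), and recall that $J_k$ commutes with holonomies. It follows that $z_k-J_k(x)y_k$ is constant on every leaf of $W_{\ge k}$ in the unstable leaf. Hence
$$z_k=J_k(x)y_k+\psi_x(y_{<k}),$$
with $\psi$ jointly Hölder.

Assume inductively that $z_{<k}$ is a polynomial in $y_{<k}$. Subtracting the transition formulas (7.1) for $z_k$ and for $J_ky_k$ shows that $\psi$ is a field of level $k-1<\ell$, with values in $\mathcal E_k'$. By Proposition 7.2 it is polynomial.

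Thus $y\mapsto z$ is a polynomial of bounded degree, and its coefficients are continuous in $x$. So $h$ is uniformly $C^\infty$ along unstable leaves. The same argument for the inverse maps gives this along stable leaves.

Journé's lemma [J] states that a function which is uniformly $C^\infty$ along two transverse continuous foliations with uniformly smooth leaves is $C^\infty$. Hence $h$ is $C^\infty$. By part (1) its derivative is invertible, so it is a $C^\infty$ diffeomorphism. ∎
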